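\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\dtt}{\frac{d}{dt}}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\title[Inviscid resistive MHD in bounded domains]{Global well-posedness of the incompressible inviscid resistive MHD in bounded domains}
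\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 35B40, 76B03, 76W05.}
\keywords{MHD; Inviscid fluids; Magnetic diffusion; Bounded domains; Global solutions.}

\begin{document}

\begin{abstract}
We study the three-dimensional incompressible MHD equations with resistivity and no viscosity in a bounded container with a perfectly conducting wall. The equilibrium is a fluid at rest in a current-free magnetic field without zeros. If the container is a smoothly deformed ball that is strictly convex along the field lines, then small smooth perturbations exist globally and decay at an algebraic rate which can be made arbitrarily high. This covers every smooth strictly convex container in any nonzero uniform field. No symmetry or Diophantine condition is imposed. The mechanism is the damping of the flow induced by the resistivity, which Wang and Xin found for a field transversal to a flat slab. In a container the field is necessarily tangent to the wall somewhere, and we show that the decay estimate is false if one such tangency is concave. For the inductionless equations, every smooth initial velocity gives a global solution once the field is strong enough.
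\end{abstract}

\maketitle

\section{Introduction}

\subsection{Formulation}

Let $\Omega\subset\R^3$ be a smooth bounded domain whose closure is diffeomorphic to a closed ball, and let $n$ be its outer normal. Fix a defining function $\rho\in C^\infty(\bar\Omega)$, so that $\rho>0$ in $\Omega$ while $\rho=0$ and $\nabla\rho\ne0$ on $\p\Omega$. The container $\Omega$ is filled with an inviscid conducting fluid and placed in a magnetic field generated outside it:
\[
\bar B\in C^\infty(\bar\Omega),\qquad \Div\bar B=0,\qquad \curl\bar B=0 .
\]
The velocity $u$, the pressure $p$ and the magnetic field $\bar B+b$ obey
\begin{equation}\label{MHD}
\begin{cases}
\dt u+u\cdot\nabla u+\nabla p=\curl b\times(\bar B+b)&\text{in }\Omega\\
\dt b=\curl E,\quad E=u\times(\bar B+b)-\kappa\curl b&\text{in }\Omega\\
\Div u=\Div b=0&\text{in }\Omega\\
u\cdot n=0,\quad b\cdot n=0,\quad E\times n=0&\text{on }\p\Omega\\
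(u,b)|_{t=0}=(u_0,b_0).
\end{cases}
\end{equation}
The boundary conditions describe an impermeable, perfectly conducting wall, and $\kappa>0$ is the magnetic diffusivity. After dividing $u,b,\bar B$ by $\kappa$ and rescaling time, we may and do take $\kappa=1$.

We make two geometric assumptions:
\begin{align}
&\bar B\ne0\quad\text{on }\bar\Omega,\label{H1}\\
&(\bar B\cdot\nabla)^2\rho<0\quad\text{at every point of $\p\Omega$ where }\bar B\cdot n=0.\label{H2}
\end{align}
Condition \eqref{H2} says that a field line tangent to the wall touches it from outside, with contact of order exactly two. Both conditions hold if $\bar B\neq0$ is constant and $\Omega$ is strictly convex, meaning that its principal curvatures are positive. They also hold for any nonvanishing field on a sufficiently small ball. Tangencies cannot be avoided, because $\p\Omega$ is connected and $\int_{\p\Omega}\bar B\cdot n=0$.

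\subsection{Physical energy-dissipation law}

Regular solutions of \eqref{MHD} satisfy
\begin{equation}\label{energy}
\frac12\dtt\int_\Omega\big(|u|^2+|b|^2\big)+\int_\Omega|\curl b|^2=0 .
\end{equation}
The dissipation does not involve $u$. When $\bar B=0$ and $b_0=0$, the system reduces to the 3D Euler equations. Any decay of the velocity must therefore come from its coupling with $\bar B$.

\subsection{Related works}

For the 2D inviscid resistive MHD on the torus, global small solutions were constructed by Zhou and Zhu \cite{ZZ} near a uniform field under parity conditions, and by Wei and Zhang \cite{WZ} near the zero field. Qiao \cite{Q} treated symmetric perturbations of a circular field in the plane. In three dimensions, Chen, Zhang and Zhou \cite{CZZ} proved the stability of a uniform field on $\mathbb T^3$ whose direction is Diophantine; see also Xie, Jiu and Liu \cite{XJL}. Jiu, Xie and Yan \cite{JXY} recently treated the field $e_3$ on $\mathbb T^3$ for symmetric data. Compressible versions of the Diophantine result are due to Wu, Xu and Zhai \cite{WXZ} and Li and Qiao \cite{LQ}.

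The work closest to ours is that of Wang and Xin \cite{WX}. They proved the global well-posedness of free interface problems in a horizontally periodic slab crossed by a uniform field with $\bar B_3\ne0$. Their key observation is that substituting the induction equation into the vorticity equation produces a damping term with coefficient $\bar B_3^2/\kappa$. They combined it with a Poincar\'e inequality along $\bar B$ and a time-weighted induction. They later treated a heat-conductive compressible fluid in a flat strip \cite{WX2}.

All these three-dimensional results concern a uniform field in a periodic geometry, where translations commute with the linearized equations. If there is a wall, it is flat and transversal to the field. To our knowledge, global existence for general small data has been open in every bounded domain of $\R^3$, including the ball. We settle this problem for the domains and fields described above.

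Two further ideas from the literature are used. The first is the integration of the steady inertialess equations along field lines, which is Kulikovskii's core flow method \cite{K}. The shear layers that form along tangent field lines are also well known in that theory; see \cite{MB}. The second is the observation of Colin de Verdi\`ere and Vidal \cite{CV} that in an ellipsoid the Leray projection commutes with the Legendre operator. Lemma \ref{comm} below is an approximate version for general domains. The underlying degenerate elliptic operators go back to Baouendi and Goulaouic \cite{BG}.

\section{Main results}

\subsection{Reformulation by the vector potential}

Let $\norm{\cdot}_r$ be the norm of $H^r(\Omega)$. Let $P$ and $P_0$ be the orthogonal projections of $L^2(\Omega)^3$ onto $(\nabla H^1)^\perp$ and $(\nabla H^1_0)^\perp$. Thus $P$ is the Leray projection, and the range of $P_0$ consists of all divergence-free fields. Set
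\[
V=\{A\in H^1:\ \Div A=0,\ A\times n=0\text{ on }\p\Omega\}.
\]
We use the following classical facts, valid for our topology (see \cite{ABDG,FT}). The projections $P,P_0$ are bounded on every $H^r$, $r\ge0$. The map $\curl:V\to PL^2$ is bijective. If $v\in L^2$, $\Div v=0$, and either $v\cdot n=0$ or $v\times n=0$, then
\begin{equation}\label{hodge0}
\norm{v}_{r+1}\ls\norm{\curl v}_r,\qquad r\ge0 .
\end{equation}
Finally, $S=\curl\curl$ with domain $V\cap H^2$ is positive, self-adjoint and invertible in $P_0L^2$, with form domain $V$.

Write $b=\curl A$ with $A\in V$, and put $J=\curl b=SA$. The induction equation and its boundary condition are then equivalent to $\dt A=P_0E$. Define
\[
Kv=P_0(Pv\times\bar B),\qquad K^*v=P(\bar B\times P_0v).
\]
The problem \eqref{MHD} becomes
\begin{equation}\label{sys}
\dt u+K^*J=F,\qquad \dt A+J=Ku+G,
\end{equation}
where
\[
F=P(J\times b-u\cdot\nabla u),\qquad G=P_0(u\times b).
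\]
Eliminating $J$ gives
\begin{equation}\label{damp}
\dt(u-K^*A)+K^*Ku=F-K^*G .
\end{equation}
This is the form that the induced damping of \cite{WX} takes in a general domain. In the interior, $K^*K$ has the symbol $(\bar B\cdot\xi)^2/|\xi|^2$, which is $\bar B_3^2$ for $\xi=e_3$. It vanishes for $\xi\perp\bar B$, and in particular for the normal direction at a tangency.

\subsection{Statement of the results}

Set
\[
\tn{f}_N=\sum_{j=0}^N\norm{\dt^jf}_{N-j},\qquad \mathcal C^N(I)=\bigcap_{j=0}^NC^j(I;H^{N-j}).
\]
For $u_0,b_0\in PL^2$, the values $\dt^ju(0)$ and $\dt^jb(0)$ are computed recursively from \eqref{MHD}. We call the data \emph{$N$-admissible} if $\tn{(u,b)(0)}_N<\infty$ and the compatibility conditions
\begin{equation}\label{compat}
\dt^jE(0)\times n=0\quad\text{on }\p\Omega,\qquad j=0,\dots,N-1,
\end{equation}
hold. Admissibility is necessary for the existence of a solution in $\mathcal C^N$.

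\begin{thm}\label{main}
Assume \eqref{H1} and \eqref{H2}. Let $k\ge12$ be an integer and $N=4k+2$. There is $\varepsilon_0>0$ such that for all $N$-admissible data with $\varepsilon:=\tn{(u,b)(0)}_N\le\varepsilon_0$, the problem \eqref{MHD} has a unique solution $(u,b)\in\mathcal C^N([0,\infty))$. It satisfies
\begin{equation}\label{mainest}
\norm{u(t)}_r+\norm{b(t)}_r\ls\varepsilon(1+t)^{r-k},\qquad r=0,\dots,2k,\quad t\ge0 .
\end{equation}
If the data are admissible to every order, the solution belongs to $C^\infty([0,\infty)\times\bar\Omega)$.
\end{thm}

The next theorem shows that \eqref{H2} cannot be dropped, even for a uniform field.

\begin{thm}\label{concave}
Let $\bar B=e_3$, and suppose that $\p_3\rho=0$ and $\p_3^2\rho>0$ at some point of $\p\Omega$. Then there are no $N\ge8$ and $\varepsilon_0,C>0$ such that all $N$-admissible data of size $\varepsilon\le\varepsilon_0$ generate global solutions with $\int_0^\infty\norm{u}_0\,dt\le C\varepsilon$.
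\end{thm}

\begin{rem}
Small data in $H^{2N}$ that satisfy \eqref{compat} are admissible, with $\varepsilon\ls\norm{(u_0,b_0)}_{2N}$. Many small smooth data are admissible to every order. To produce them, start from the equilibrium and apply a small smooth body force for a finite time. By Proposition \ref{local}, the state reached when the force has been switched off has this property.
\end{rem}

\begin{rem}
The estimate \eqref{mainest} loses derivatives, and we do not claim that the highest norms stay bounded. The value of $N$ is not optimized. Degenerate tangencies are covered by neither theorem, and Theorem \ref{concave} does not assert blow-up.
\end{rem}

\begin{rem}
The proof also applies to the inductionless model of liquid metals. There it gives global solutions for large data in a strong field; see Section \ref{sec_ind}.
\end{rem}

\subsection{Strategy of the proof}

In a slab, tangential derivatives commute with the linear system, and the damping controls the normal derivatives. Both facts fail here, and the energy estimates contain linear errors that are not small. We therefore allow the high norms to grow, and compare the cost of a derivative with the decay that it buys.

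The comparison is made in Sobolev spaces $X^\sigma$ on the closed manifold $\{|w|^2=\rho(x)\}\subset\R^3\times\R^2$. In these spaces a normal derivative counts twice and a tangential derivative once. The operator $K$ commutes with $\sigma$ derivatives up to an error of order $\sigma-1$. Pairing this error with the Ohmic dissipation gives, in essence, $\dtt|u|_\sigma^2\ls|u|_{\sigma-1}^2$. So \emph{each derivative costs a factor $t^{1/2}$}.

Next we invert $K^*K$ by integrating along field lines. Under \eqref{H2}, the field lines lift to the orbits of an $SO(3)$ action on the manifold. Integration along them is then a bounded operation, even where they shrink to points. The inverse loses at most three derivatives. So \emph{three derivatives buy a factor $t^{-1}$} for the linear flow.

Suppose now that $|u|_\sigma\ls t^{\sigma/2-k}$. To recover the rate $t^{-k}$ from Duhamel's formula, we need about $3k$ derivatives of the quadratic terms. These have size $t^{3k/2-2k+O(1)}$, which is integrable for large $k$. Thus the argument closes because $3\cdot\frac12<2$. A loss of four derivatives would not suffice.

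\subsection{Notation}

The constants in $\ls$ depend only on $\Omega$, $\bar B$ and the indices of regularity. The $L^2$ product is $(\cdot,\cdot)$. We write $\rho_i=\p_i\rho$ and sum over repeated coordinate indices. For a vector $v$ we put $v_h=(v_1,v_2)$ and $v_h^\perp=(-v_2,v_1)$. A vector field is \emph{tangential} if it is tangent to $\p\Omega$; it is identified with the derivative along it.

\subsection{Organization of the paper}

Section \ref{sec_hodge} develops the calculus in $X^\sigma$. Section \ref{sec_stat} inverts the damping operator, and Section \ref{sec_lin} derives the linear decay. Section \ref{sec_apriori} contains the nonlinear estimates and Section \ref{sec_local} the local theory. Theorems \ref{main} and \ref{concave} are proved in Sections \ref{sec_global} and \ref{sec_concave}. Section \ref{sec_ind} treats the inductionless problem, and the appendix records elementary properties of $X^\sigma$.

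\section{Hodge-type estimates in lifted spaces}\label{sec_hodge}

This section does not use \eqref{H1} or \eqref{H2}. The set
\[
M=\{(x,w)\in\bar\Omega\times\R^2:\ |w|^2=\rho(x)\}
\]
is a smooth closed manifold of dimension four. We identify functions on $\Omega$ with functions on $M$ that are invariant under rotations of $w$. For $\sigma\in\mathbb Z$, let $X^\sigma$ be the invariant part of $H^\sigma(M)$. Up to equivalence of norms, these spaces do not depend on $\rho$ and are preserved by diffeomorphisms of $\bar\Omega$.

We say that an operator has \emph{order $m$} if it is bounded from $X^{\sigma+m}$ to $X^\sigma$ for all $\sigma\ge0$. By Lemma \ref{tools}, smooth tangential fields have order one, while $\p_i$ and $\rho\p_i\p_j$ have order two.

Put $Z_{ij}=\rho_i\p_j-\rho_j\p_i$ and $\NN=\nabla\rho\cdot\nabla$. The fields $Z_{ij}$ are tangential and divergence-free, and
\begin{equation}\label{frame}
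(\rho+|\nabla\rho|^2)\p_j=\rho\p_j+\rho_iZ_{ij}+\rho_j\NN .
\end{equation}
Define
\[
L=-4\Div(\rho\nabla\,\cdot\,)-\sum_{i<j}Z_{ij}^2 .
\]
If $\theta$ is the argument of $w$, then $d\mu=dx\,d\theta/2\pi$ is a smooth positive density on $M$. The normal to $M$ is parallel to $(-\nabla\rho,2w)$, so
\[
(Lf,f)=\int_\Omega\Big((4\rho+|\nabla\rho|^2)|\nabla f|^2-(\NN f)^2\Big)=\int_M(4\rho+|\nabla\rho|^2)|\nabla_Mf|^2\,d\mu .
\]
Hence $L$ is the restriction of a rotation-invariant, self-adjoint elliptic operator on $M$. We may therefore norm $X^\sigma$ by
\[
\Lambda=(1+L)^{1/2},\qquad (f,g)_\sigma=(\Lambda^\sigma f,\Lambda^\sigma g),\qquad |f|_\sigma=\norm{\Lambda^\sigma f}_0 .
\]
On vector fields, $L$ acts on each Cartesian component.

\begin{lem}\label{comm}
Let $T$ be one of $P,P_0,K,K^*$. Then $T$ is bounded on every $X^\sigma$, and for each integer $s\ge1$,
\begin{equation}\label{commest}
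|(Tf,g)_s-(f,T^*g)_s|\ls\min\{|f|_s|g|_{s-1},\,|f|_{s-1}|g|_s\}.
\end{equation}
\end{lem}

\begin{proof}
For $q\in C^\infty(\bar\Omega)$ one has
\[
\Div(\rho\nabla\p_lq)=\p_l(\rho\Delta q)+Z_{jl}\p_jq .
\]
For $Z=Z_{ij}$ there is a smooth matrix $C$ with $\nabla Zq=(Z+C)\nabla q$, so that $\nabla Z^2q=(Z+C)^2\nabla q$. Consequently
\[
L\nabla q=\nabla\tilde Lq+R\nabla q,\qquad \tilde L=-4\rho\Delta-\sum_{i<j}Z_{ij}^2,
\]
where the entries of $R$ are sums of tangential fields and smooth functions. Both $R$ and $R^*$ map $X^{\sigma+1}$ to $X^\sigma$ for all $\sigma\in\mathbb Z$. Note that $\tilde Lq$ vanishes on $\p\Omega$ whenever $q$ does.

Let $\Pi$ be $P$ or $P_0$, and let $Q=1-\Pi$. These projections preserve smooth fields, and on such fields we have just shown that $\Pi LQ=\Pi RQ$. Taking adjoints gives $QL\Pi=QR^*\Pi$. Hence
\begin{equation}\label{LP}
[L,\Pi]=QR^*\Pi-\Pi RQ .
\end{equation}
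If $\Pi$ is bounded on $X^\sigma$, then \eqref{LP} gives $|\Pi v|_{\sigma+2}\ls|v|_{\sigma+2}+|\Pi v|_{\sigma+1}$ for smooth $v$. The last term is absorbed by interpolation. Starting from $\sigma=0$, induction, interpolation and duality show that $\Pi$ is bounded on all $X^\sigma$. By \eqref{LP}, $[L,\Pi]$ then maps $X^{\sigma+1}$ to $X^\sigma$ for all $\sigma\in\mathbb Z$.

Multiplication by a smooth matrix has the same two properties, and they are inherited by products. So $[(1+L)^s,T]$ maps $X^{\sigma+2s-1}$ to $X^\sigma$. The left side of \eqref{commest} equals $|([(1+L)^s,T]f,g)|$, and we conclude by taking $\sigma=1-s$ and $\sigma=-s$.
\end{proof}

\begin{lem}\label{hodge}
Let $\sigma\ge0$, $v\in H^{\sigma+1}$ and $\Div v=0$. If $v\cdot n=0$ or $v\times n=0$ on $\p\Omega$, then $|v|_{\sigma+1}\ls|\curl v|_\sigma$. In particular, $|S^{-1}J|_{\sigma+2}\ls|J|_\sigma$ for $J\in P_0X^\sigma$.
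\end{lem}

\begin{proof}
Let $Z$ be a smooth tangential field. Modulo smooth matrices applied to $v$,
\[
Zv\equiv\curl(v\times Z),\qquad Zv\equiv\nabla(Z\cdot v)-Z\times\curl v .
\]
If $v\cdot n=0$, then $v\times Z$ is normal to $\p\Omega$, so its curl is tangential; in this case put $\Pi=P$. If $v\times n=0$, then $Z\cdot v=0$ on $\p\Omega$; in this case put $\Pi=P_0$. In both cases $(1-\Pi)\curl(v\times Z)=0$ and $\Pi\nabla(Z\cdot v)=0$. Applying $1-\Pi$ to the first identity and $\Pi$ to the second, we get from Lemma \ref{comm}
\[
|Zv|_\sigma\ls|\curl v|_\sigma+|v|_\sigma .
\]
Since $\Div v=0$, we also have $\NN v_l=Z_{jl}v_j+\rho_j(\p_jv_l-\p_lv_j)$. By \eqref{frame} and Lemma \ref{tools},
\[
|v|_{\sigma+1}\ls|\nabla v|_\sigma+|v|_\sigma\ls|\curl v|_\sigma+|v|_\sigma .
\]
Induction on $\sigma$, starting from \eqref{hodge0}, proves the first claim. The second follows by applying it twice for smooth $J$ and using density.
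\end{proof}

The last lemma shows that transport behaves as an operator of order one, although $\nabla$ has order two.

\begin{lem}\label{transport}
For divergence-free tangential fields $v$ there are finite decompositions
\[
v\cdot\nabla=\sum_mc_m(v)Z_m,\qquad [L,v\cdot\nabla]=\sum_mc_m'(v)D_m .
\]
Here the $Z_m$ are fixed tangential fields and the $D_m$ are fixed operators of order two. The coefficients are linear in $v$ and satisfy $|c_m(v)|_\sigma\ls|v|_{\sigma+1}$ and $|c'_m(v)|_\sigma\ls|v|_{\sigma+2}$ for $\sigma\ge0$.
\end{lem}

\begin{proof}
By density and Lemma \ref{comm} we may take $v$ smooth. The function $a=v\cdot\nabla\rho$ vanishes on $\p\Omega$. Since $\Div v=0$,
\[
\NN a=\rho_iZ_{ji}v_j+v_j\NN\rho_j .
\]
So $|\nabla a|_\sigma\ls|v|_{\sigma+1}$ by \eqref{frame}. By Lemma \ref{tools}, $\alpha=a/\rho$ satisfies $|\alpha|_\sigma\ls|v|_{\sigma+1}$. The first decomposition now follows from
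\[
(\rho+|\nabla\rho|^2)\,v\cdot\nabla=(v_j+\alpha\rho_j)\,\rho\p_j+\rho_iv_jZ_{ij}.
\]
For the second, a direct computation gives, with $Z=Z_{ij}$,
\begin{align*}
[\Div(\rho\nabla\,\cdot\,),v\cdot\nabla]&=\Div(\rho\nabla v_i)\p_i+2(\p_jv_i)\rho\p_i\p_j-\alpha\rho\Delta-v_i(\p_i\rho_j)\p_j,\\
[Z^2,v\cdot\nabla]&=[Z,[Z,v]]\cdot\nabla+2\big([Z,v]\cdot\nabla\big)Z .
\end{align*}
Every term but the last has the required form. The Lie bracket $[Z,v]$ is divergence-free and tangential, so the first decomposition takes care of the last term.
\end{proof}

\section{The stationary problem}\label{sec_stat}

In this section and the next two we assume \eqref{H1} and \eqref{H2}. Our aim here is the following result.

\begin{prop}\label{inverse}
There is a linear map $f\mapsto u$ from $PX^3$ to $PL^2$ such that $K^*Ku=f$ and $|u|_\sigma\ls|f|_{\sigma+3}$ for all $\sigma\ge0$.
\end{prop}

\subsection{Flux coordinates}

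\begin{lem}\label{flux}
There are a smooth bounded simply connected domain $D\subset\R^2$, a defining function $h$ of $D$, and a diffeomorphism of $\bar\Omega$ onto
\[
\{(x_h,\zeta)\in\bar D\times\R:\ \zeta^2\le h(x_h)\}
\]
which preserves volume and orientation and maps $\bar B$ to $\p_\zeta$.
\end{lem}

\begin{proof}
The field $\bar B$ has a potential, which increases at the rate $|\bar B|^2\ge c>0$ along its flow. So the maximal forward and backward times $\tau_\pm(x)$ for which the trajectory of $x$ remains in $\bar\Omega$ are finite. By \eqref{H2}, a maximal trajectory in $\bar\Omega$ is either a single point of tangency, or an arc in $\Omega$ with two transversal endpoints. Set
\[
\zeta=(\tau_--\tau_+)/2,\qquad h=(\tau_++\tau_-)^2/4 .
\]
Near an arc these functions are smooth by the implicit function theorem.

Near a tangency, extend $\bar B$ and $\rho$ smoothly and choose coordinates $(y,z)\in\R^2\times\R$ with $\bar B=\p_z$. At the tangency $\rho=\p_z\rho=0$ and $\p_z^2\rho<0$. The Malgrange preparation theorem \cite{GG} therefore gives, locally,
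\[
\rho=c(y,z)\big(\tilde h(y)-(z-m(y))^2\big)
\]
with smooth $c>0$, $m$ and $\tilde h$. Here $\nabla\tilde h\ne0$ because $\nabla\rho\ne0$. Thus $\zeta=z-m$ and $h=\tilde h$ are smooth there too.

We have $\bar B\cdot\nabla\zeta=1$ and $\bar B\cdot\nabla h=0$. It follows that $\bar D=\{\zeta=0\}$ is a compact surface with boundary, that $h$ is a defining function on it, and that the flow of $\bar B$ identifies $\{\zeta^2\le h\}\subset\bar D\times\R$ with $\bar\Omega$. The surface is a deformation retract of $\bar\Omega$, hence a disc, and we identify it with the unit disc. Since $\Div\bar B=0$, the volume form is $\gamma(x_h)\,dx_1\wedge dx_2\wedge d\zeta$ with $\gamma\ne0$. Replacing $x_1$ by $\int_0^{x_1}\gamma(\tau,x_2)\,d\tau$ makes $\gamma=1$.
\end{proof}

For the rest of this section we use these coordinates, with $x_3=\zeta$ and $\rho=h-\zeta^2$. Then
\[
M=\{(x_h,\omega)\in\bar D\times\R^3:\ |\omega|^2=h(x_h)\},\qquad \omega=(\zeta,w).
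\]
The group $SO(3)$ acts isometrically on $M$ by rotating $\omega$, and its orbits are the lifts of the field lines. Functions on $D$ are regarded as functions on $\Omega$ independent of $\zeta$.

\subsection{Integration along the field lines}

Define
\[
\av f=\frac1{2\sqrt h}\int_{-\sqrt h}^{\sqrt h}f\,d\zeta,\qquad If=\int_{-\sqrt h}^\zeta(f-\av f)\,d\zeta',\qquad I'f=If+\zeta\av f .
\]
Thus $If=0$ on $\p\Omega$ and $\p_\zeta I'f=f$. The next lemma takes the place of the Poincar\'e inequality along $\bar B$ in \cite{WX}.

\begin{lem}\label{chord}
The operators $\av{\cdot}$, $I$ and $I'$ have order zero, and $\nabla I$ has order one. In particular they preserve $C^\infty(\bar\Omega)$.
\end{lem}

\begin{proof}
Let $f$ be smooth. The area element of a sphere is a constant multiple of $d\zeta\,d\theta$. So $\av f$ is the average of $f$ over $SO(3)$, and $|\av f|_\sigma\ls|f|_\sigma$.

Let $\Theta_i=w_i\p_\zeta-\zeta\p_{w_i}$ for $i=1,2$, and $\Theta_3=\p_\theta$. These fields generate the action. The operator $\Delta_*=\sum\Theta_i^2$ has the eigenvalues $-l(l+1)$, $l=0,1,\dots$. So on functions with zero average on each orbit, $\Delta_*^{-1}$ and $\Theta_i\Delta_*^{-1}$ are bounded in $L^2(M)$. They commute with the Laplace--Beltrami operator of $M$, and are therefore bounded in every $H^\sigma(M)$.

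Put $g=\Delta_*^{-1}(f-\av f)$. This function is smooth and independent of $\theta$, so $g\in C^\infty(\bar\Omega)$. With $\chi=\p_\zeta g$ we find
\[
\Theta_ig=w_i\chi\quad(i=1,2),\qquad \Delta_*g=\p_\zeta(\rho\chi).
\]
Hence
\[
If=\rho\chi=w\cdot(w\chi),\qquad \norm{w\chi}_{H^\sigma(M)}\ls|f|_\sigma .
\]
So $I$ and $I'$ have order zero, and tangential derivatives of $If$ lose one order.

It remains to bound one transversal derivative near $\p\Omega$. Take collar coordinates $(y,\rho)$ with $y\in\p\Omega$. Then $(y,w)$ are coordinates on $M$, and
\[
\p_\rho(If)=\p_\rho(\rho\chi)=\tfrac12\Div_w(w\chi).
\]
This also loses only one order.
\end{proof}

\subsection{The equation on the space of field lines}

The following degenerate problem has the form of the lake equation with depth $\sqrt h$; compare \cite{BM}. We prove the estimate that we need.

\begin{lem}\label{lake}
Let $a$ be a smooth, symmetric, positive definite matrix on $\bar D$. For $Y\in C^\infty(\bar D)^2$ there is $q\in C^\infty(\bar D)$, with $\nabla q$ linear in $Y$, such that
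\[
\Div\big(\sqrt h\,(a\nabla q+Y)\big)=0\ \text{ in }D,\qquad |\nabla q|_\sigma\ls|Y|_\sigma\ \text{ for all }\sigma\ge0 .
\]
\end{lem}

\begin{proof}
For functions on $D$, the norm $|\cdot|_0$ is that of $L^2(2\sqrt h\,dx_h)$. Let $\mathcal G$ be the closure of $\nabla C^\infty(\bar D)$ in this norm. The Lax--Milgram theorem gives a unique $\nabla q\in\mathcal G$ with
\begin{equation}\label{weak}
\int_D\sqrt h\,(a\nabla q+Y)\cdot\nabla q'=0\quad\text{for all }q'\in C^\infty(\bar D).
\end{equation}
Interior elliptic regularity gives the smoothness and the estimates away from $\p D$.

The flow $\Phi_\tau$ of $Z=\nabla^\perp h\cdot\nabla$ preserves $\bar D$, $h$ and the area. So $\nabla(q\circ\Phi_\tau)\in\mathcal G$ solves \eqref{weak} with the pulled-back coefficients, which depend smoothly on $\tau$. It is therefore a smooth function of $\tau$ with values in $\mathcal G$. Differentiating $j$ times at $\tau=0$ gives, inductively,
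\begin{equation}\label{tang}
|\nabla Z^jq|_0\ls\sum_{i\le j}|Z^iY|_0\ls|Y|_j .
\end{equation}

Near $\p D$ use coordinates $(y,r)$, with $y$ periodic and $r=h$. Then $Z$ is a nonvanishing multiple of $\p_y$. The identity \eqref{weak} keeps its form, with a new positive definite $a$ and with $Y$ multiplied by a smooth matrix. Put $W=a\nabla q+Y$. By \eqref{tang}, $\p_y^jW\in L^2(\sqrt r\,dy\,dr)$ for all $j$. The test functions in \eqref{weak} need not vanish at $r=0$, so
\[
\sqrt r\,W^r=-\int_0^r\sqrt{\tau}\,\p_yW^y(y,\tau)\,d\tau .
\]
With $\mathcal Mg(y,r)=\int_0^1\sqrt\tau\,g(y,\tau r)\,d\tau$, we obtain
\begin{equation}\label{normal}
\p_rW^r=-\big(1-\tfrac12\mathcal M\big)\p_yW^y,\qquad \p_r(\p_yq)=\p_y(\p_rq).
\end{equation}
Since $a^{rr}>0$, the gradient $\nabla q$ is a combination of $W^r$, $\p_yq$ and $Y$ with smooth coefficients. The dilation $r\mapsto\tau r$ has norm at most $\tau^{-3/4}$ on $L^2(\sqrt r\,dr)$, so $\mathcal M$ is bounded on the associated weighted Sobolev spaces. Induction on $i$ in \eqref{normal} now shows that all $\p_r^i\p_y^j\nabla q$ lie in $L^2(\sqrt r\,dy\,dr)\subset L^1(dy\,dr)$. Hence $q\in C^\infty(\bar D)$.

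Over this neighborhood of $\p D$, the pair $(y,\omega)$ is a coordinate system on $M$. There $r=|\omega|^2$, and $\nabla_\omega=2\omega\p_r$ on functions of $(y,r)$. The operator $\mathcal M$ averages the dilations $\omega\mapsto\sqrt\tau\omega$, so it is bounded on the Sobolev spaces in $\omega$. Fix $\sigma$ and set
\[
n_l=\sum_{i\le l}\sum_{j\le\sigma-i}\norm{\nabla_\omega^i\p_y^j\nabla q}_{L^2(dy\,d\omega)} .
\]
Then \eqref{tang} gives $n_0\ls|Y|_\sigma$, and \eqref{normal} gives $n_l\ls n_{l-1}+|Y|_\sigma$ for $1\le l\le\sigma$. This proves the estimate.
\end{proof}

\subsection{Proof of Proposition \ref{inverse}}

By density we may take $f$ smooth. We represent vector fields by their components in flux coordinates. Let $\g$ be the matrix of the Euclidean metric in these coordinates, and let $\nabla,\Div,\times$ denote the coordinate operations. Since the volume form is standard, it suffices to solve
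\begin{equation}\label{stat}
\begin{cases}
e_3\times J=\g f+\nabla p,\quad \Div J=0&\text{in }\Omega\\
u\times e_3=\g J+\nabla\phi,\quad \Div u=0&\text{in }\Omega\\
\phi=0,\quad u\cdot\nabla\rho=0&\text{on }\p\Omega .
\end{cases}
\end{equation}
Indeed, \eqref{stat} implies $u=Pu$, $J=Ku$ and $K^*J=f$. Note that $e_3\times v=(v_h^\perp,0)$.

\emph{Step 1. The current.} Put $\tilde f=\g f$, $p^1=-I'\tilde f_3$ and
\[
J^1=-\big((\tilde f_h+\nabla_hp^1)^\perp,\ I'(\p_1\tilde f_2-\p_2\tilde f_1)\big).
\]
By Lemma \ref{chord}, $|J^1|_\sigma\ls|f|_{\sigma+2}$. For any $q,c\in C^\infty(\bar D)$, the first line of \eqref{stat} is solved by
\[
J=J^1+(\nabla^\perp q,c),\qquad p=p^1-q .
\]
We choose $q$ and $c$ so that
\begin{equation}\label{solv}
\av{\g J}_3=0,\qquad \Div(\sqrt h\,W)=0,\quad\text{where }W=\av{\g J}_h^\perp .
\end{equation}
We have $\av{\g J}=\av{\g J^1}+\av\g(\nabla^\perp q,c)$, and $\av\g$ is smooth and positive definite on $\bar D$. The first condition therefore expresses $c$ algebraically in terms of $\av{\g J^1}$ and $\nabla q$. Substituting, we get $\av{\g J}_h=Y'+\g'\nabla^\perp q$. Here $\g'$ is the Schur complement of $\av\g_{33}$, which is positive definite, and $|Y'|_\sigma\ls|J^1|_\sigma$. Thus $W=-(a\nabla q-Y'^\perp)$, where $a$ is $\g'$ conjugated by a right-angle rotation. Lemma \ref{lake} supplies $q$, and
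\begin{equation}\label{Jest}
|J|_\sigma\ls|f|_{\sigma+2}.
\end{equation}

\emph{Step 2. The velocity.} Put $\phi=-I(\g J)_3$ and $v=(\g J)_h^\perp$, so that $\av v=W$ and $v=\p_\zeta Iv+W$. Define
\begin{equation}\label{udef}
u=(\nabla_h^\perp\phi,\,0)+(\p_\zeta Iv,\,-\Div_hIv)+(W,\,-\zeta\Div W).
\end{equation}
Then $\phi=0$ on $\p\Omega$, and $\p_\zeta\phi=-(\g J)_3$ by \eqref{solv}. Also $u_h=(\g J+\nabla\phi)_h^\perp$. Hence $u\times e_3=\g J+\nabla\phi$.

The first two fields in \eqref{udef} are curls of fields vanishing on $\p\Omega$, so they are divergence-free and tangential. The third is clearly divergence-free. On $\p\Omega$ its product with $\nabla\rho=(\nabla h,-2\zeta)$ equals $W\cdot\nabla h+2h\Div W$, which vanishes by \eqref{solv}. Thus \eqref{stat} holds.

Finally, $\zeta\p_jW=-\frac12Z_{3j}W$ for $j=1,2$, because $W$ does not depend on $\zeta$. Together with Lemma \ref{chord}, this gives $|u|_\sigma\ls|J|_{\sigma+1}$. By \eqref{Jest} the proof is complete. \qed

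\section{Linear decay estimates}\label{sec_lin}

We return to Cartesian coordinates. Let $\HH=PL^2\times V$, with $\norm{(u,A)}_\HH^2=\norm u_0^2+\norm{\curl A}_0^2$. The linear part of \eqref{sys} is
\[
\LL(u,A)=(-K^*SA,\ Ku-SA),\qquad D(\LL)=\{(u,A)\in\HH:\ A\in D(S),\ Ku-SA\in V\}.
\]
For $U=(u,A)\in D(\LL)$ one has $(\LL U,U)_\HH=-\norm{SA}_0^2$. The equation $(1-\LL)U=(f,a)\in\HH$ reduces to
\[
(S^{-1}+1+KK^*)SA=a+Kf,\qquad u=f-K^*SA .
\]
It is solvable, and $Ku-SA=A-a\in V$. By the Lumer--Phillips theorem, $\LL$ generates a contraction semigroup on $\HH$.

\begin{prop}\label{lindecay}
For every integer $l\ge1$ and $U\in\HH\cap X^{3l}$,
\[
\norm{e^{t\LL}U}_\HH\ls(1+t)^{-l}|U|_{3l}.
\]
\end{prop}

\begin{proof}
We first show that each time derivative gains a factor $t^{-1}$. Let $U\in D(\LL^2)$ and $(u,A)=e^{t\LL}U$. Put $J=SA$ and $e_j=\norm{\dt^j(u,A)}_\HH^2$. Then
\[
e_0'=-2\norm J_0^2,\qquad e_1'=-2\norm{\dt J}_0^2,\qquad \norm{\dt A}_1\ls\norm{\dt J}_0 .
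\]
From $Ku=J+\dt A$ and $\dt u=-K^*J$ we get
\[
\dtt\norm{Ku}_0^2=-2\norm{\dt u}_0^2+2(\dt A,K\dt u)\le-\norm{\dt u}_0^2+C\norm{\dt J}_0^2 .
\]
So for a large constant $C_1$, the function $e_*=\norm{Ku}_0^2+C_1e_1$ satisfies
\[
e_*'+e_1\le0,\qquad e_*\ls\norm J_0^2+\norm{\dt J}_0^2 .
\]
It follows that $\int_0^\infty te_1\,dt\le\int_0^\infty e_*\,dt\ls e_0(0)+e_1(0)$. Since $e_1$ is nonincreasing,
\[
\norm{\LL e^{t\LL}U}_\HH\ls(1+t)^{-1}\big(\norm U_\HH+\norm{\LL U}_\HH\big).
\]
By density this holds for $U\in D(\LL)$. Writing $e^{t\LL}=e^{t\LL/2}e^{t\LL/2}$, we obtain by induction
\begin{equation}\label{Ll}
\norm{\LL^le^{t\LL}U}_\HH\ls(1+t)^{-l}\sum_{i=0}^l\norm{\LL^iU}_\HH,\qquad U\in D(\LL^l).
\end{equation}

Now let $U=(f,a)\in\HH\cap X^{\sigma+3}$ with $\sigma\ge0$. Use Proposition \ref{inverse} to solve $K^*Ku=K^*a-f$, and put $U^1=(u,S^{-1}(Ku-a))$. Then $U^1\in D(\LL)$ and $\LL U^1=U$. By Lemmas \ref{comm} and \ref{hodge},
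\[
\norm{U^1}_\HH+|U^1|_\sigma\ls|U|_{\sigma+3}.
\]
For $U\in\HH\cap X^{3l}$ we repeat this $l$ times. This gives $U^l\in D(\LL^l)$ with $\LL^lU^l=U$ and $\sum_{i\le l}\norm{\LL^iU^l}_\HH\ls|U|_{3l}$. It remains to apply \eqref{Ll} to $U^l$.
\end{proof}

\section{Global energy estimates}\label{sec_apriori}

Fix $k\ge12$, $s=4k$ and $N=s+2$. In this section $(u,b)\in\mathcal C^N([0,T])$ is a solution with $T\ge1$ and $\varepsilon=\tn{(u,b)(0)}_N\le1$. Define
\begin{equation}\label{Xdef}
\X=\X(T)=\sup_{0\le t\le T}\sum_{j+\sigma\le s}(1+t)^{k-(j+\sigma)/2}\big(|\dt^ju|_\sigma+|\dt^jb|_\sigma+|\dt^jJ|_\sigma\big),
\end{equation}
where $j,\sigma\ge0$ and the single term $|\dt^sJ|_0$ is omitted. We call $j+\sigma$ the \emph{level} of a term. Let $\Y$ be the same expression restricted to levels at most $s-1$, and $\X_0$ the same expression restricted to $\sigma=0$. We assume throughout that $\X\le1$, and we write
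\[
\varepsilon_1=\varepsilon+\X^{3/2}.
\]

\subsection{Estimates of the nonlinear terms}

\begin{lem}\label{nonlin}
Each of the quantities
\begin{align*}
&|\dt^j(u\times b)|_\sigma&&(j+\sigma\le s),\\
&|\dt^j(J\times b)|_\sigma&&(j+\sigma\le s,\ j<s),\\
&|\dt^j(u\cdot\nabla u)|_\sigma&&(j+\sigma\le s-1)
\end{align*}
is $\ls\X^2(1+t)^{(j+\sigma+5)/2-2k}$. Moreover,
\begin{equation}\label{topcomm}
\norm{\dt^s(J\times b)-\dt^sJ\times b}_0+\norm{[\dt^s,u\cdot\nabla]u}_0+\norm{[\Lambda^s,u\cdot\nabla]u}_0\ls\X^2(1+t)^{5/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $m=j+\sigma$, with $m=s$ in \eqref{topcomm}. We expand by the Leibniz rule in time and on $M$. We claim that in each resulting product the $L^2$ norms of the two factors are bounded by terms of \eqref{Xdef} whose levels satisfy
\[
m_1,m_2\le s,\qquad m_1+m_2\le m+2 .
\]
This is clear for the cross products. For $u\cdot\nabla u$ it follows from the first decomposition in Lemma \ref{transport}. That decomposition also handles the terms $\dt^iu\cdot\nabla\dt^{s-i}u$, $1\le i\le s-1$, of the time commutator. The remaining term $\dt^su\cdot\nabla u$ has levels $s$ and $2$. Finally,
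\[
[\Lambda^s,u\cdot\nabla]u=\sum_{i=0}^{s/2-1}(1+L)^i\,[L,u\cdot\nabla]\,(1+L)^{s/2-1-i}u .
\]
By the second decomposition in Lemma \ref{transport}, the levels here are at most $d+2$ and $s-d$, with $0\le d\le2i\le s-2$. This proves the claim.

Now estimate the factor of lower level in $L^\infty$, using $H^3(M)\subset L^\infty(M)$. Its level becomes at most $s/2+4\le s$. So the product is $\ls\X^2(1+t)^{(m_1+m_2+3)/2-2k}$, as required.
\end{proof}

\subsection{Decay estimates}

\begin{prop}\label{decay}
It holds that $\norm{(u,b)(t)}_0\ls\varepsilon_1(1+t)^{-k-1}$.
\end{prop}

\begin{proof}
The field $G$ need not belong to $V$, so we work with $U=(u,A-S^{-1}G)$. By \eqref{sys}, $U(t)\in D(\LL)$ and
\[
\dt U=\LL U+\mathcal F,\qquad \mathcal F=(F-K^*G,\ -S^{-1}\dt G)\in\HH .
\]
Since $3k+3\le s-1$, Lemmas \ref{comm}, \ref{hodge} and \ref{nonlin} give
\[
|\mathcal F|_{3k+3}\ls\X^2(1+t)^{(9-k)/2},\qquad \norm{\mathcal F}_\HH+\norm G_0\ls\X^2(1+t)^{3-2k}.
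\]
In Duhamel's formula we use Proposition \ref{lindecay} with $l=k+1$ for the data and on $[0,t/2]$, and the contraction property on $[t/2,t]$. This yields
\[
\norm{U(t)}_\HH\ls(1+t)^{-k-1}\Big(\varepsilon+\X^2\int_0^{t/2}(1+\tau)^{(9-k)/2}d\tau\Big)+\X^2(1+t)^{4-2k}.
\]
The integral is bounded because $k\ge12$. Since $\norm{(u,b)}_0\ls\norm U_\HH+\norm G_0$, the result follows.
\end{proof}

\subsection{Estimates of the time derivatives}

\begin{prop}\label{time}
It holds that $\X_0\ls\varepsilon_1$.
\end{prop}

\begin{proof}
Applying $\dt^s$ to \eqref{sys} gives the identity
\[
\frac12\dtt\norm{\dt^s(u,b)}_0^2+\norm{\dt^sJ}_0^2=(\dt^sF,\dt^su)+(\dt^sG,\dt^sJ).
\]
The term $u\cdot\nabla\dt^su$ contributes nothing. The two terms containing $\dt^sJ$ are at most
\[
\tfrac12\norm{\dt^sJ}_0^2+C\norm{\dt^sG}_0^2+C|b|_3^2\norm{\dt^su}_0^2\le\tfrac12\norm{\dt^sJ}_0^2+C\X^4(1+t)^5 .
\]
The others are $\ls\X^3(1+t)^{k+5/2}$ by \eqref{topcomm}. As $k+7/2\le2k-2$, integration gives
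\[
\norm{\dt^s(u,b)}_0\ls\varepsilon_1(1+t)^{k-1}.
\]
Every $t\in[0,T]$ lies in a unit subinterval of $[0,T]$. On that subinterval the Landau--Kolmogorov inequality reads
\[
\sup\norm{\dt^jf}_0\ls\sup\norm f_0+\big(\sup\norm f_0\big)^{1-j/s}\big(\sup\norm{\dt^sf}_0\big)^{j/s}.
\]
With Proposition \ref{decay} and $s=4k$, it yields
\[
\norm{\dt^j(u,b)}_0\ls\varepsilon_1(1+t)^{j/2-k-1},\qquad 0\le j\le s .
\]
For $j\le s-1$, the second equation in \eqref{sys} then gives
\[
\norm{\dt^jJ}_0\ls\norm{\dt^ju}_0+\norm{\dt^{j+1}b}_0+\norm{\dt^jG}_0\ls\varepsilon_1(1+t)^{j/2-k}.\qedhere
\]
\end{proof}

\subsection{Estimates at the highest level}

\begin{prop}\label{top}
It holds that $\X\ls\varepsilon_1+\Y$.
\end{prop}

\begin{proof}
By \eqref{sys},
\[
\frac12\dtt|u|_s^2+(K^*J,u)_s=(F,u)_s .
\]
We use \eqref{commest} and substitute $Ku=J+\dt A-G$. This brings out the induced damping:
\[
(K^*J,u)_s\ge|J|_s^2-C|J|_s\big(|u|_{s-1}+|\dt A|_s+|G|_s\big).
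\]
On the right side we use \eqref{commest} for $P$, together with $(u\cdot\nabla\Lambda^su,\Lambda^su)=0$. By Lemma \ref{nonlin},
\[
|(F,u)_s|\ls\big(|J\times b|_s+|u\cdot\nabla u|_{s-1}+\norm{[\Lambda^s,u\cdot\nabla]u}_0\big)|u|_s\ls\X^3(1+t)^{k+5/2}.
\]
By Lemma \ref{hodge}, $|\dt A|_s\ls|\dt J|_{s-2}$, which has level $s-1$. Cauchy's inequality now gives
\begin{equation}\label{growth}
\dtt|u|_s^2+|J|_s^2\ls(\Y^2+\X^3)(1+t)^{2k-1}.
\end{equation}
Hence $|u|_s\ls(\varepsilon_1+\Y)(1+t)^k$.

We check the same bound for the other terms of level $s$. For $\norm{\dt^sb}_0$ it follows from Proposition \ref{time}. For $0\le j\le s-1$, the system \eqref{sys} and Lemmas \ref{comm} and \ref{hodge} give
\begin{align*}
|\dt^{j+1}u|_{s-j-1}+|\dt^jb|_{s-j}&\ls|\dt^jJ|_{s-j-1}+|\dt^jF|_{s-j-1},\\
|\dt^jJ|_{s-j}&\ls|\dt^ju|_{s-j}+|\dt^{j+1}b|_{s-j-1}+|\dt^jG|_{s-j}.
\end{align*}
The right side of the first line is controlled by $\Y$ and Lemma \ref{nonlin}. This bounds all terms of level $s$ in $u$ and $b$, and the second line then bounds those in $J$.
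\end{proof}

\subsection{The a priori estimate}

\begin{thm}\label{apriori}
If $T\ge1$, $\varepsilon\le1$ and $\X(T)\le1$, then $\X(T)\le C_*\big(\varepsilon+\X(T)^{3/2}\big)$, with $C_*$ independent of $T$.
\end{thm}

\begin{proof}
For each $j\le s-1$, interpolate between $X^0$ and $X^{s-j}$. The exponent of the weight in \eqref{Xdef} is affine in $\sigma$, so $\Y\le\delta\X+C_\delta\X_0$ for every $\delta>0$. Take $\delta$ small and combine this with Propositions \ref{time} and \ref{top}.
\end{proof}

\section{Local well-posedness}\label{sec_local}

This section does not use \eqref{H1} or \eqref{H2}. As in \cite{WX}, we iterate between the magnetic and the hydrodynamic equations.

\begin{prop}\label{local}
Let $N\ge8$, and let the data be $N$-admissible, of size $\varepsilon$. Then \eqref{MHD} has a unique maximal solution in $\mathcal C^N([0,T^*))$, and the following hold.
\begin{enumerate}
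\item If $T^*<\infty$, then $\tn{(u,b)}_7$ is unbounded on $[0,T^*)$.
\item Given $T<\infty$, if $\varepsilon$ is small enough, then $T^*>T$ and $\sup_{[0,T]}\tn{(u,b)}_N\le C_T\varepsilon$.
\end{enumerate}
The same is true with a smooth body force $f$ that vanishes near the initial time, if $\sup_t\tn f_N$ is added to $\varepsilon$.
\end{prop}

\begin{proof}
\emph{The magnetic part.} Consider $\dt A+SA=\tilde G$, where $\tilde G\in\mathcal C^N$ is divergence-free. Suppose that its time derivatives of order less than $N$ at $t=0$ are those of $P_0(u\times(\bar B+b))$ computed from the data. Then $\dt^{j+1}A(0)=P_0\dt^jE(0)\in V$ for $j<N$, by \eqref{compat} and \eqref{hodge0}. The energy theory for the self-adjoint operator $S$ applies to the differentiated equations. It gives $A\in C^N([0,T];V)$ and
\begin{equation}\label{l1}
\dtt\norm{\dt^jb}_0^2+\norm{\dt^jJ}_0^2\le\norm{\dt^j\tilde G}_0^2,\qquad j\le N .
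\end{equation}
Apply \eqref{hodge0} to $\dt^jJ=\dt^j\tilde G-\dt^{j+1}A$ for $j=N-1,\dots,0$ in turn. We find $b\in\mathcal C^N$ and
\begin{equation}\label{l2}
\tn b_N\ls\norm{\dt^Nb}_0+\tn{\tilde G}_{N-1},\qquad \norm J_N\ls\tn b_N+\norm{\tilde G}_N .
\end{equation}

\emph{The hydrodynamic part.} We use the classical local theory of the Euler equations in a bounded domain \cite{T,KL}. For $u_0\in PH^N$ and $\tilde F\in L^\infty_tH^N$, the equation $\dt u+P(u\cdot\nabla u)=P\tilde F$ has a unique solution in $C_tH^N$, on a time interval depending only on the norms of $u_0$ and $\tilde F$. It satisfies
\begin{equation}\label{l3}
\dtt\norm u_N\ls\norm u_{N-1}\norm u_N+\norm{\tilde F}_N .
\end{equation}
Differentiating the equation in time bounds $\tn u_N$ by a function of $\norm u_N$ and $\tn{\tilde F}_{N-1}$. If $\tn u_{N-1}\le R$, this bound is linear:
\begin{equation}\label{l4}
\tn u_N\le C(R)\big(\norm u_N+\tn{\tilde F}_{N-1}\big).
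\end{equation}

\emph{The iteration.} Consider the pairs $(\tilde u,\tilde b)\in\mathcal C^N([0,T])$ that have norm at most $R$ and have the prescribed time derivatives of order less than $N$ at $t=0$. For large $R$ such pairs exist, by the usual extension in time (see the appendix of \cite{WX}). Solve the magnetic part with $\tilde G=P_0(\tilde u\times(\bar B+\tilde b))$, and then the hydrodynamic part with $\tilde F=J\times(\bar B+\tilde b)$. The new pair $(u,b)$ again has the prescribed initial derivatives.

Let $C_0$ denote constants depending only on $\varepsilon$. We have $\tn{\tilde G}_N\le C(R)$, and integration in time gives $\tn{(\tilde G,\tilde b)}_{N-1}\le C_0+TC(R)$. For $T$ small depending on $R$, \eqref{l1} and \eqref{l2} therefore give
\[
\tn b_N+\tn{\tilde F}_{N-1}\le C_0,\qquad \norm{\tilde F}_N\le C(R).
\]
After decreasing $T$, \eqref{l3} and the time-differentiated equation give $\tn u_N\le C_0$. So for large $R$ the set of pairs is mapped into itself.

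Denote by $\delta$ the difference of two iterates. The $L^2$ energy estimates give
\[
\sup\norm{\delta b}_0^2+\int_0^T\norm{\delta J}_0^2\le C(R)T\sup\norm{\delta(\tilde u,\tilde b)}_0^2,\qquad
\sup\norm{\delta u}_0\le C(R)\int_0^T\big(\norm{\delta J}_0+\norm{\delta\tilde b}_0\big).
\]
So the map is a contraction in $C_tL^2$ for small $T$. The iterates converge in $\mathcal C^{N-1}$ to a solution with $\tn{(u,b)}_N$ essentially bounded. For this solution $\dt^N\tilde G\in L^2_tL^2$ and $\tilde F\in L^\infty_tH^N$. Hence $\dt^Nb\in C_tL^2$ and $u\in C_tH^N$, and the equations then give $(u,b)\in\mathcal C^N$. The difference estimate also proves uniqueness. The existence time depends only on $\varepsilon$, and the solution is admissible at each later time.

\emph{Continuation.} Suppose that $\tn{(u,b)}_{N-1}\le R$, and set
\[
e=\norm u_N^2+\norm{\dt^Nb}_0^2+\tn{(u,b)}_{N-1}^2 .
\]
By \eqref{l2} and \eqref{l4}, $\tn{(u,b)}_N^2\le C(R)e$. Since $N\ge8$, at most one factor of each product is of top order. So $\tn{\tilde G}_N^2+\norm{\tilde F}_N^2\le C(R)e$, and \eqref{l1} and \eqref{l3} give $e'\le C(R)e$. Gronwall's inequality, applied successively at the orders $8,\dots,N$, proves (1). A continuity argument with $R=1$ proves (2). A body force is simply added to $\tilde F$.
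\end{proof}

\section{Global well-posedness}\label{sec_global}

\begin{proof}[Proof of Theorem \ref{main}]
For small $\varepsilon$, Proposition \ref{local} gives $T^*>1$ and $\X(1)\le C\varepsilon$. We may enlarge $C_*$ so that $C_*\ge C$. The function $\X(T)$ is continuous on $[1,T^*)$. If $\varepsilon_0$ is small, Theorem \ref{apriori} and a continuity argument show that
\[
\X(T)\le2C_*\varepsilon\quad\text{for all }T<T^* .
\]
By Lemma \ref{tools}, $\norm f_r\ls|f|_{2r}$. Since $s\ge14$, the norm $\tn{(u,b)}_7$ is therefore bounded on bounded subsets of $[0,T^*)$. Hence $T^*=\infty$. The same embedding gives \eqref{mainest}. The last assertion follows from Proposition \ref{local}(1), applied at every order.
\end{proof}

\section{The problem with a concave tangency}\label{sec_concave}

\begin{proof}[Proof of Theorem \ref{concave}]
Place the tangency at the origin, and extend $\rho$ smoothly with negative values outside $\bar\Omega$. Choose $l>0$ and a small disc $O\subset\R^2$ about the origin with the following properties: $\p_3^2\rho>0$ on $O\times[-3l,3l]$; $\rho>0$ on $\bar O\times\{l\le|x_3|\le3l\}$; and
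\[
m(x_h)=\min_{|x_3|\le3l}\rho(x_h,x_3)
\]
is smooth in $O$, with $m(0)=0$ and $\nabla m\ne0$. Take $\psi_1\in C_c^\infty(O)$ with $\Delta_h\psi_1=-1$ on a smaller concentric disc $O'$. Take $\psi_2\in C_c^\infty(-2l,-l)$ nonnegative and not identically zero. Then
\[
f=\big(\psi_2(x_3)\nabla_h^\perp\psi_1,\ 0\big)\in C_c^\infty(\Omega)
\]
is divergence-free.

\emph{Step 1. The equation $K^*Kv=f$ has no solution $v\in PL^2$.} Suppose that it has one. Then $J=Kv=v\times e_3-\nabla\phi$ with $\phi\in H_0^1$, and $e_3\times J=f+\nabla p$. Take the third component of the curl of the last identity, and use $\Div J=0$ and $J_3=-\p_3\phi$. This gives
\[
\p_3^2\phi=\psi_2\Delta_h\psi_1 .
\]
For almost every $x_h\in O'$, the function $\phi(x_h,\cdot)$ vanishes at the endpoints of each component of the vertical section of $\Omega$. Consider the component that contains $(l,2l)$.

If $m(x_h)<0$, this component misses the support of $\psi_2$, so $\phi=0$ on it. If $m(x_h)>0$, it contains $[-3l,3l]$. By the maximum principle, $\phi\ge c>0$ on $(l,2l)$, with $c$ independent of $x_h$. So on $O'\times(l,2l)$ the function $\min(\phi,c)/c$ is the indicator of $\{m>0\}$. This contradicts $\phi\in H^1$.

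\emph{Step 2. The estimate in the theorem would produce a solution.} Take $\eta\in C_c^\infty(-1,0)$ with $\int\eta=1$. Start from the equilibrium at $t=-1$, and apply the body force $\delta\eta(t)f$. By Proposition \ref{local}, the solution is $O(\delta)$ in $\mathcal C^N$ on each fixed time interval as $\delta\to0$. In particular it is $N$-admissible at $t=0$, with size $O(\delta)$.

If the estimate held, then together with \eqref{energy} it would give
\[
\int_{-1}^\infty\norm u_0\,dt\ls\delta,\qquad \int_0^\infty\norm J_0^2\,dt\ls\delta^2 .
\]
For $T\ge1$ we can therefore choose $t_*\in[T,2T]$ with $\norm{(u,A)(t_*)}_0\ls\delta T^{-1/2}$. The fields $v_{\delta,T}=\delta^{-1}\int_{-1}^{t_*}u\,dt$ are uniformly bounded in $L^2$. Integrating \eqref{damp}, with the force included, we find
\[
\norm{K^*Kv_{\delta,T}-f}_0\le CT^{-1/2}+C_T\delta .
\]
Let $\delta\to0$ and then $T\to\infty$. A weak limit point of $v_{\delta,T}$ solves $K^*Kv=f$, which contradicts Step 1.
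\end{proof}

\section{The inductionless problem}\label{sec_ind}

At low magnetic Reynolds number the induced field is neglected \cite{MB}. For an inviscid fluid in a perfectly conducting container, the equations become
\begin{equation}\label{ind}
\begin{cases}
\dt u+u\cdot\nabla u+\nabla p=\lambda J\times\bar B,\quad J=u\times\bar B-\nabla\phi&\text{in }\Omega\\
\Div u=\Div J=0&\text{in }\Omega\\
u\cdot n=0,\quad \phi=0&\text{on }\p\Omega .
\end{cases}
\end{equation}
The parameter $\lambda>0$ is proportional to the square of the field strength. No higher compatibility conditions arise.

\begin{thm}
Assume \eqref{H1} and \eqref{H2}, and let $k\ge12$ and $N=4k+2$. There is $C>0$ with the following property. For every $u_0\in PH^N$ and every $\lambda>C\norm{u_0}_N$, the problem \eqref{ind} has a unique solution $u\in C([0,\infty);H^N)$ with $u(0)=u_0$, and
\[
\norm{u(t)}_r\ls\norm{u_0}_N(1+\lambda t)^{r-k},\qquad r=0,\dots,2k .
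\]
\end{thm}

\begin{proof}
Replacing $u(t)$ by $\lambda^{-1}u(t/\lambda)$, we may assume that $\lambda=1$ and that $\varepsilon=\norm{u_0}_N$ is small. The equation is then
\[
\dt u+K^*Ku=-P(u\cdot\nabla u).
\]
The operator $K^*K$ is bounded on every $H^r$. So the hydrodynamic part of Section \ref{sec_local} gives a unique local solution, which continues as long as $\norm u_7$ is bounded.

Define $\X$ and $\Y$ as in \eqref{Xdef}, keeping only the terms $|u|_\sigma$, and suppose that $\X\le1$. The spectral theorem and Proposition \ref{inverse} give
\[
\norm{e^{-tK^*K}f}_0\ls(1+t)^{-l}|f|_{3l},\qquad f\in PX^{3l}.
\]
The Duhamel argument of Proposition \ref{decay} then yields $\norm u_0\ls(\varepsilon+\X^2)(1+t)^{-k-1}$. The proof of \eqref{growth} applies with $J=Ku$, the terms $\dt A$, $G$ and $J\times b$ being absent. Interpolation gives $\X\ls\varepsilon+\X^{3/2}$, and we conclude as in Section \ref{sec_global}.
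\end{proof}

\appendix
\section{Analytic tools}

\begin{lem}\label{tools}
The space $C^\infty(\bar\Omega)$ equals $\bigcap_\sigma X^\sigma$ and is dense in each $X^\sigma$. Smooth tangential fields map $X^{\sigma+1}$ to $X^\sigma$ for all $\sigma\in\mathbb Z$. For integers $\sigma\ge0$ the following hold.
\begin{enumerate}
\item $|f|_\sigma\ls\norm f_\sigma$ and $|f|_{\sigma+1}\ls|\nabla f|_\sigma+|f|_\sigma$.
\item $|\nabla f|_\sigma+|\rho\nabla^2f|_\sigma\ls|f|_{\sigma+2}$. Hence $\norm f_\sigma\ls|f|_{2\sigma}$.
\item If $f$ is smooth and vanishes on $\p\Omega$, then $|f/\rho|_\sigma\ls|\nabla f|_\sigma+|f|_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Away from $\p\Omega$ the norms $|\cdot|_\sigma$ and $\norm\cdot_\sigma$ are equivalent. Near $\p\Omega$ we use collar coordinates $(y,\rho)$ on $\Omega$ and $(y,w)$ on $M$, with $\rho=|w|^2$. By Whitney's theorem on even functions, a smooth function that is radial in $w$ is smooth in $(y,\rho)$. This identifies $\bigcap X^\sigma$, and density follows by averaging smooth approximations over $\theta$.

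A tangential field $Z$ lifts to the smooth vector field $Z+\frac{Z\rho}{2\rho}\,w\cdot\nabla_w$ on $M$, which gives its mapping property. Part (1) is the chain rule.

For (2), note that $\Delta_wf=4\p_\rho(\rho\p_\rho f)$. Thus
\[
\p_\rho f(y,w)=\frac14\int_0^1(\Delta_wf)(y,\sqrt\tau w)\,d\tau,\qquad \rho\p_\rho^2f=\frac14\Delta_wf-\p_\rho f .
\]
The dilation $w\mapsto\sqrt\tau w$ has norm at most $C\tau^{-1/2}$ on $H^\sigma$, which is integrable in $\tau$. So $\p_\rho$ and $\rho\p_\rho^2$ have order two. The other second-order terms of $\rho\nabla^2$ are products of two tangential fields.

Part (3) follows in the same way from $f/\rho=\int_0^1(\p_\rho f)(y,\sqrt\tau w)\,d\tau$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABDG} C. Amrouche, C. Bernardi, M. Dauge, V. Girault. Vector potentials in three-dimensional non-smooth domains. \emph{Math. Methods Appl. Sci.} 21 (1998), 823--864.

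\bibitem{BG} M. S. Baouendi, C. Goulaouic. R\'egularit\'e et th\'eorie spectrale pour une classe d'op\'erateurs elliptiques d\'eg\'en\'er\'es. \emph{Arch. Rational Mech. Anal.} 34 (1969), 361--379.

\bibitem{BM} D. Bresch, G. M\'etivier. Global existence and uniqueness for the lake equations with vanishing topography: elliptic estimates for degenerate equations. \emph{Nonlinearity} 19 (2006), 591--610.

\bibitem{CZZ} W. Chen, Z. Zhang, J. Zhou. Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain. \emph{Sci. China Math.} 65 (2022), 309--318.

\bibitem{CV} Y. Colin de Verdi\`ere, J. Vidal. The spectrum of the Poincar\'e operator in an ellipsoid. arXiv:2305.01369.

\bibitem{FT} C. Foias, R. Temam. Remarques sur les \'equations de Navier--Stokes stationnaires et les ph\'enom\`enes successifs de bifurcation. \emph{Ann. Scuola Norm. Sup. Pisa} (4) 5 (1978), 29--63.

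\bibitem{GG} M. Golubitsky, V. Guillemin. \emph{Stable Mappings and Their Singularities}. Springer, 1973.

\bibitem{JXY} Q. Jiu, Y. Xie, Z. Yan. Global regularity for non-resistive or non-viscous MHD system on the torus. arXiv:2602.04293.

\bibitem{KL} T. Kato, C. Y. Lai. Nonlinear evolution equations and the Euler flow. \emph{J. Funct. Anal.} 56 (1984), 15--28.

\bibitem{K} A. G. Kulikovskii. Slow steady flows of a conducting fluid at large Hartmann numbers. \emph{Fluid Dynamics} 3 (1968).

\bibitem{LQ} J. Li, L. Qiao. Global well-posedness of the inviscid resistive isentropic compressible MHD system. arXiv:2508.13627.

\bibitem{MB} U. M\"uller, L. B\"uhler. \emph{Magnetofluiddynamics in Channels and Containers}. Springer, 2001.

\bibitem{Q} Y. Qiao. Global well-posedness for 2D inviscid and resistive MHD system near an equilibrium. arXiv:2310.17134.

\bibitem{T} R. Temam. On the Euler equations of incompressible perfect fluids. \emph{J. Funct. Anal.} 20 (1975), 32--43.

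\bibitem{WX} Y. Wang, Z. Xin. Global well-posedness of free interface problems for the incompressible inviscid resistive MHD. \emph{Comm. Math. Phys.} 388 (2021), 1323--1401.

\bibitem{WX2} Y. Wang, Z. Xin. Global well-posedness of the inviscid heat-conductive resistive compressible MHD in a strip domain. \emph{Commun. Math. Res.} 38 (2022), 1--27.

\bibitem{WZ} D. Wei, Z. Zhang. Global well-posedness for the 2-D MHD equations with magnetic diffusion. \emph{Commun. Math. Res.} 36 (2020), 377--389.

\bibitem{WXZ} J. Wu, F. Xu, X. Zhai. Magnetic stabilization of compressible flows: global existence in 3D inviscid non-isentropic MHD equations. arXiv:2507.00888.

\bibitem{XJL} Y. Xie, Q. Jiu, J. Liu. Sharp decay estimates and asymptotic stability for incompressible MHD equations without viscosity or magnetic diffusion. \emph{Calc. Var. Partial Differential Equations} 63 (2024).

\bibitem{ZZ} Y. Zhou, Y. Zhu. Global classical solutions of 2D MHD system with only magnetic diffusion on periodic domain. \emph{J. Math. Phys.} 59 (2018), 081505.

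\end{thebibliography}

\end{document}
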